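\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGL}{PGL}
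\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Symp}{Sp}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Nonvanishing of Triple Product Central $L$-Values]
{Second Moments and Positive Proportion Nonvanishing of
Triple Product $L$-Functions in the Level Aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a newform $h$ of weight $2k$ on $\Gamma_0(N)$, where $N$ is a product of
an odd number of distinct primes. For every large prime $q$ we prove that
$L(\frac12,f\times g\times h)\neq0$ for a positive proportion of the pairs
$(f,g)$ of newforms of weight $2k$ and level $Nq$ with mutually inverse
characters modulo $q$. We also bound the second moment of these values by its
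expected order. The proof compares a mollified second moment with the
$L^2$-norm of a non-cuspidal Yoshida lift on a Humbert surface.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

A triple product $L$-function with root number $+1$ is expected to vanish only
rarely at the central point. This paper proves nonvanishing for a positive
proportion of a family in which one form is fixed and the other two have large
square-free level.

Throughout, $k\geq1$, the integer $N$ is a product of an odd number of distinct
primes, and $h$ is a fixed newform of weight $2k$ on $\Gamma_0(N)$. Implied
constants may depend on $h$, and $q$ is a prime which is large in terms of $h$.
All $L$-functions are taken without Archimedean factors and have central point
$\frac12$.

Let $\cX_q$ be the set of even non-real Dirichlet characters modulo $q$. For
$\chi\in\cX_q$ let $\cF_{2k}(Nq,\chi)$ be the set of normalized newforms of
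weight $2k$, level $Nq$ and character $\chi$. It has $\asymp q$ elements. Put
\begin{gather*}
\mathcal P(\chi)=\cF_{2k}(Nq,\chi)\times\cF_{2k}(Nq,\bar\chi),\\
\cN(\chi)=\#\{(f,g)\in\mathcal P(\chi): L(\tfrac12,f\times g\times h)\neq0\}.
\end{gather*}
That the characters of $f$ and $g$ be inverse to each other is the usual
condition for the triple product to be self-dual. As $\chi$ varies we obtain a
family of $\asymp q^3$ $L$-functions of degree $8$ and conductor $N^5q^4$.

\begin{Theorem}[Main Theorem]\label{main}
For every sufficiently large prime $q$,
\begin{equation}\label{main1}
\sum_{\chi\in\cX_q}\cN(\chi)\gg q^3 .
\end{equation}
More precisely, $\cN(\chi)>0$ for all $\chi\in\cX_q$, and for every
$0<\theta<1$,
\begin{equation}\label{main2}
\frac1q\sum_{\chi\in\cX_q}\Big(\frac{q^2}{\cN(\chi)}\Big)^{\theta}\ll_\theta1 .
\end{equation}
\end{Theorem}

\begin{remark}
1) Feigon and Whitehouse \cite{FW} (for weight $2$ and prime level) and Guan
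\cite{Guan} evaluated the first moment over $f,g$ when all three forms are
newforms on $\Gamma_0(N)$ and $N$ grows. Guan deduced from the convexity bound
that $\gg N^{3/4-\epsilon}$ of the roughly $N^2$ values are nonzero. In our
family that argument gives $\cN(\chi)\gg q^{1-\epsilon}$. Even with the
Lindel\"of Hypothesis in place of convexity it gives only $q^{2-\epsilon}$.
Other averages of triple product values are treated by Blomer \cite{Bl} and
Huang \cite{Hu}. We know of no earlier positive proportion theorem for triple
products of growing square-free level.

2) Our family is different from that of \cite{FW,Guan}. Here $h$ is independent
of the growing parameter, and the average over $\chi$ is used in an essential
way. We prove nothing new when all three forms have the same growing level and
trivial character. We have not computed the proportion in \eqref{main1}.

3) Theorem \ref{adelic} below also covers pairs of newforms on $\Gamma_0(Nq^2)$
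that have the same supercuspidal type at $q$.
\end{remark}

Galois conjugation turns \eqref{main2} into a bound for a single character.

\begin{Corollary}\label{single}
For every $\chi\in\cX_q$,
\[\cN(\chi)\gg_\epsilon q^2\Big(\frac{\varphi(\ord\chi)}{q}\Big)^{1+\epsilon}.\]
In particular $\cN(\chi)\gg_\epsilon q^2(\log\log q)^{-1-\epsilon}$ if $\chi$
generates the group of even characters.
\end{Corollary}

Without the mollifier, our method bounds the second moment by the order that
random matrix models predict. For $p\mid N$ let
$\varepsilon_p=-a_p(f)a_p(g)a_p(h)p^{-3(k-1)}$ be the local root number.

\begin{Theorem}\label{second}
We have
\[\sum_{\chi\in\cX_q}\
\sum_{\substack{(f,g)\in\mathcal P(\chi)\\ \varepsilon_p=-1,\ \forall p\mid N}}
\frac{L(\frac12,f\times g\times h)^2}{L(1,f,\Ad)L(1,g,\Ad)}\ll q^3\log q .\]
\end{Theorem}

\subsection{Periods and Yoshida lifts}

Let $D$ be the definite quaternion algebra of discriminant $N$. By the work of
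Harris--Kudla \cite{HK} and Ichino \cite{Ich}, our central values are essentially
squares of trilinear periods on $D^\times$. A second moment of $L$-values is
therefore a fourth moment of periods.

B\"ocherer, Furusawa and Schulze-Pillot \cite{BFS} restricted the Yoshida lift
\cite{Yo} of two forms $h_1,h_2$ to the product $\cH\times\cH$ of two upper half
planes. They found that the coefficient of $f\otimes g$ is the product of the
periods of $(f,g,h_1)$ and $(f,g,h_2)$. For $h_1=h_2=h$, the norm of the
restriction is thus a fourth moment of periods. The use of the norm of a theta
series to reach a fourth moment is also the basis of the work of Khayutin,
Nelson and Steiner on sup-norms \cite{KS,KNS}.

\subsection{Equidistribution of Humbert surfaces}

Applied directly, this construction requires a Yoshida lift whose level grows
with $q$. Our first observation is that after summing over $\chi$ one can use
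the \emph{fixed} lift $F$ of $(h,h)$, restricted to the Humbert surface of
discriminant $q^2$. This surface is the main part of the $q$-th Hecke translate
of $\cH\times\cH$, so it equidistributes in the Siegel threefold.

The idea of deriving averages of $L$-values from the equidistribution of
translated periods is developed by Venkatesh \cite{Ve} and Nelson--Venkatesh
\cite{NV}. Wen \cite{Wen} has recently used it to get power-size nonvanishing
counts for definite orthogonal groups. In our case $F$ is not square-integrable.
The main term comes from the cusps, and it has to be estimated without losing
any factor that grows with $q$.

\subsection{Outline of the proof and organization of the paper}

Section \ref{prelim} treats the first moment and states an adelic version of the
Main Theorem. Section \ref{yoshida} constructs $F$ and computes how Hecke
operators act on its constant term.

In Section \ref{spectral} we introduce a mollifier in the manner of Selberg
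(cf.\ \cite{IS,KM}), and bound the mollified second moment by an integral over
the Humbert surface. One factor of the mollifier serves to make this integral
converge, much as in the regularization of Kudla and Rallis \cite{KR}.

In Section \ref{geometric} we estimate the integral. Following Zagier \cite{Za},
we subtract an incomplete Eisenstein series from the integrand. The remainder is
bounded and equidistribution applies to it, while the subtracted series unfolds
to Rankin--Selberg integrals for $h$. Section \ref{applications} deduces the
results stated above.

\section{Preliminaries}\label{prelim}

We write $\lambda_\pi(n)$ for the normalized Hecke eigenvalues of $\pi$, and
$\lambda(n)$ for those of the representation $\pi_h$ generated by $h$. Deligne's
bound is used freely. We put $e(x)=e^{2\pi ix}$ and denote by $\eta$ the
quadratic character modulo $q$.

\subsection{Representations of $\PGL(2,\FF_q)$}

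Let $\Sigma$ be the set of irreducible representations $\sigma$ of
$\PGL(2,\FF_q)$ with $\dim\sigma=q\pm1$ and
$\sigma\otimes(\eta\circ\det)\not\cong\sigma$. They are self-dual, and
$|\tr\sigma(\gamma)|\leq2$ for $\gamma\neq1$. The principal series $\sigma_\xi$
induced from $(\xi,\xi^{-1})$ lies in $\Sigma$ exactly when $\xi^2$ is not real.

Let $\Delta\in\FF_q^\times$ be a non-square and $t\in\FF_q$. The matrices of
trace $t$ and determinant $\Delta$ form a single regular semisimple class. Let
$\Theta_\sigma(t,\Delta)$ be the value of $\tr\sigma$ on it. Then
$\Theta_\sigma(ut,u^2\Delta)=\Theta_\sigma(t,\Delta)$ for $u\in\FF_q^\times$.

\begin{Lemma}\label{bessel}
For every $\beta:\FF_q\to\CC$,
\[\sum_{\sigma\in\Sigma}\Big|\sum_t\beta(t)\Theta_\sigma(t,\Delta)\Big|^2
\leq3\sum_{j\in\FF_q^\times}\Big|\sum_t\beta(t)e(-jt/q)\Big|^2.\]
\end{Lemma}

\begin{proof}
We first check that $\sum_t\Theta_\sigma(t,\Delta)=0$. For $\sigma_\xi$ the sum
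is $\sum_{x\in\FF_q^\times}\xi(x^2/\Delta)=0$. For cuspidal $\sigma$ it is
$-\sum_{x\bar x=\Delta}\zeta(x)$, where $\zeta$ is a character of
$\FF_{q^2}^\times/\FF_q^\times$ with $\zeta^2\neq1$. This vanishes because
$\zeta(y/\bar y)=\zeta(y)^2$. So we may assume that $\beta$ has mean zero.

Two traces $t,t'$ give the same class in $\PGL(2,\FF_q)$ only if $t'=\pm t$. The
centralizer has order at most $q+1$ if $t\neq0$, and at most $2(q+1)$ if $t=0$.
By column orthogonality the left side is at most $2(q+1)\sum_t|\beta(t)|^2$. Now
apply Parseval's identity.
\end{proof}

\subsection{Brandt matrices and periods}

For $\sigma\in\Sigma$ let $\cF(\sigma)$ be the set of cuspidal representations
$\pi$ of $\PGL(2,\A)$ of weight $2k$ that are unramified outside $Nq$, are
unramified twists of the Steinberg representation at each $p\mid N$, and contain
$\sigma$ on restriction to $\PGL(2,\Z_q)$. For such $\pi$, the vectors of
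$\pi_q$ fixed by the principal congruence subgroup of level $q$ form one copy of
$\sigma$, and $\pi$ has conductor $Nq^2$.

If $\xi^2=\chi\in\cX_q$, then
\begin{equation}\label{twist}
(\pi_1,\pi_2)\longmapsto(\pi_1\otimes\xi,\ \pi_2\otimes\xi^{-1})
\end{equation}
is a bijection $\cF(\sigma_\xi)^2\to\mathcal P(\chi)$. It preserves the triple
product and adjoint $L$-functions.

Fix a maximal order $\cO\subset D$ and an isomorphism $\cO_q\cong M(2,\Z_q)$.
Let $\rho$ be the irreducible unitary representation of
$D_\infty^\times/\R^\times$ of dimension $2k-1$. Let $\cA_\sigma$ be the space
of functions $\phi:\widehat D^\times\to V_\rho\otimes V_\sigma$ with
\[\phi(\gamma xu)=(\rho(\gamma)\otimes\sigma(u_q)^{-1})\phi(x)
\qquad(\gamma\in D^\times,\ u\in\widehat\cO^\times).\]
Choose representatives $x_i$ of
$D^\times\backslash\widehat D^\times/\widehat\cO^\times$ that have reduced norm
$1$ and are trivial at almost all primes, hence at $q$. Put
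$I_{ij}=D\cap x_i\widehat\cO x_j^{-1}$ and $\Gamma_i=I_{ii}^\times$, and let
$I_{ij}(n)$ be the set of elements of $I_{ij}$ of reduced norm $n$. We have
$\#I_{ij}(n)\ll\sum_{d\mid n}d$ for $(n,N)=1$. Give $\cA_\sigma$ the inner
product $\sum_i|\Gamma_i|^{-1}\langle\phi(x_i),\phi'(x_i)\rangle$. For
$(n,Nq)=1$ the Hecke operators
\[(T_n\phi)(x_i)=\frac1{\sqrt n}\sum_j\frac1{|\Gamma_j|}
\sum_{\alpha\in I_{ij}(n)}(\rho\otimes\sigma)(\alpha)\phi(x_j)\]
are self-adjoint. By the Jacquet--Langlands correspondence and multiplicity one
\cite{JL}, $\cA_\sigma$ has an orthonormal basis
$(\phi_\pi)_{\pi\in\cF(\sigma)}$ with $T_n\phi_\pi=\lambda_\pi(n)\phi_\pi$.
Similarly $h$ gives a nonzero $V_\rho$-valued eigenfunction $\phi_h$, with
$\sigma$ replaced by the trivial representation.

Fix a nonzero equivariant map $\iota:V_\rho\to\End(V_\rho)$, which exists by the
Clebsch--Gordan rule. Put $M_i=\iota(\phi_h(x_i))$ and define an operator $M$ on
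$\cA_\sigma$ by $(M\phi)(x_i)=(M_i\otimes1)\phi(x_i)$. Set
\[w(\pi_1,\pi_2)=|\langle M\phi_{\pi_2},\phi_{\pi_1}\rangle|^2 .\]
The inner product here is a trilinear period on $D^\times$. By \cite{HK}, such a
period can be nonzero only if the central value is nonzero:
\begin{equation}\label{HK}
w(\pi_1,\pi_2)\neq0\ \Longrightarrow\
L(\tfrac12,\pi_1\otimes\pi_2\otimes\pi_h)\neq0 .
\end{equation}

For $\alpha,\beta\in D_\infty^\times$ put
$P_{ij}(\alpha,\beta)=\tr(M_i^*\rho(\alpha)M_j\rho(\bar\beta))/(|\Gamma_i||\Gamma_j|)$.
For integers $m,n\geq1$ and $t\in\Q$ put
\[a(m,t,n)=\frac1{\sqrt{mn}}\sum_{i,j}
\sum_{\substack{\alpha\in I_{ij}(m),\ \beta\in I_{ij}(n)\\
\Tr_D(\alpha\bar\beta)=t}}P_{ij}(\alpha,\beta).\]
These numbers do not depend on $q$. Note that
$a(1,2,1)=\sum_i|\Gamma_i|^{-1}\tr(M_i^*M_i)>0$.

\begin{Lemma}\label{traces}
Let $\sigma\in\Sigma$, and let $\pi,\pi_1,\pi_2$ run over $\cF(\sigma)$. If
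$(mn,Nq)=1$ and $\eta(mn)=-1$, then
\begin{equation}\label{tr1}
\sum_{\pi_1,\pi_2}w(\pi_1,\pi_2)\lambda_{\pi_1}(m)\lambda_{\pi_2}(n)
=\sum_ta(m,t,n)\Theta_\sigma(t,mn).
\end{equation}
If $r<q/2$ and $(r,N)=1$, then, with $C_0=2(2k-1)\sum_i|\Gamma_i|^{-1}$,
\begin{align}
\sum_{\pi_1,\pi_2}w(\pi_1,\pi_2)\lambda_{\pi_1}(r)\lambda_{\pi_2}(r)
&=2a(1,2,1)\frac{\lambda(r)}{\sqrt r}\dim\sigma+O(r^2),\label{tr2}\\
\sum_\pi\lambda_\pi(r^2)&=\frac{C_0}{r}\dim\sigma+O(r^2).\label{tr3}
\end{align}
\end{Lemma}

\begin{proof}
For any $m,n$ prime to $Nq$, the left side of \eqref{tr1} equals
\[\tr(M^*T_mMT_n)=\frac1{\sqrt{mn}}\sum_{i,j}
\sum_{\alpha\in I_{ij}(m),\ \beta\in I_{ij}(n)}
P_{ij}(\alpha,\beta)\tr\sigma(\alpha\bar\beta),\]
because $\overline{I_{ij}}=I_{ji}$. This gives \eqref{tr1}.

Suppose that an element of $I_{ii}(r^2)$ has trace $t$ and is scalar modulo $q$.
Then $q^2$ divides $4r^2-t^2\in[0,q^2)$, so the element is $\pm r$. For $m=n=r$,
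the terms with $\beta\neq\pm\alpha$ therefore have
$|\tr\sigma(\alpha\bar\beta)|\leq2$ and contribute $O(r^2)$. The terms with
$\beta=\pm\alpha$ give the main term of \eqref{tr2}, since $\iota$ is equivariant
and $T_r\phi_h=\lambda(r)\phi_h$. The same argument applied to $\tr T_{r^2}$
gives \eqref{tr3}.
\end{proof}

\subsection{Adjoint $L$-values and the Main Theorem in adelic form}

For $\pi,\pi'\in\cF(\sigma)$ and $\epsilon\in\{0,1\}$, the Rankin--Selberg method
gives
\begin{equation}\label{RS}
\lim_{x\to\infty}\frac1x\sum_{\substack{n\leq x\\(n,Nq)=1}}
\lambda_\pi(n)\lambda_{\pi'}(n)\eta(n)^\epsilon=
\begin{cases}R(\pi),&\text{if }\pi=\pi',\ \epsilon=0,\\0,&\text{otherwise,}\end{cases}
\end{equation}
where $R(\pi)\asymp L(1,\pi,\Ad)$. Here we use that
$\pi\otimes\eta\notin\cF(\sigma)$, by the definition of $\Sigma$. The next lemma
will remove these weights (cf.\ \cite{KM}).

\begin{Lemma}\label{weights}
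For each $A>0$ we have $\sum_{\pi\in\cF(\sigma)}R(\pi)^{-A}\ll_Aq$, uniformly in
$\sigma\in\Sigma$.
\end{Lemma}

\begin{proof}
Since $\pi$ has a Steinberg component, it is not dihedral. Hence
$L(s)=L(s,\pi,\Ad)$ is entire and has no zero with $|s-1|\leq c/\log q$, for some
fixed $c>0$ (\cite[Appendix]{HL}, \cite[\S5.12]{IK}). Let $s_0=1+1/\log q$. For
$1\leq s\leq s_0$ the Hadamard product gives
\[\frac{L'}{L}(s)=\sum_\varrho\Re\frac1{s-\varrho}+O(\log q).\]
Each summand is nonnegative. By the zero-free disc it is at most a constant
times its value at $s_0$, and $L'/L(s_0)\ll\log q$. Thus $L'/L\ll\log q$ on
$[1,s_0]$. With $Y=q^{1/5}$ we get
\[R(\pi)\asymp L(s_0)\asymp
\exp\Big(\sum_{p\leq Y,\ p\nmid N}\frac{\lambda_\pi(p^2)}p\Big).\]
For $2\leq z\leq Y$, \eqref{tr3} gives
\[\sum_{\pi}\Big|\sum_{z<p\leq Y,\ p\nmid N}\frac{\lambda_\pi(p^2)}p\Big|^2
\ll\frac qz+Y^4\ll\frac qz .\]
Since $\lambda_\pi(p^2)\geq-1$, it follows that $R(\pi)^{-1}\ll\log z$ with
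$O(q/z)$ exceptions, and with no exceptions when $z=Y$. Summing over
$z=2,4,8,\dots$ proves the lemma.
\end{proof}

\begin{Theorem}[Main Theorem, adelic version]\label{adelic}
Let $\cN(\sigma)$ be the number of pairs $(\pi_1,\pi_2)\in\cF(\sigma)^2$ with
$w(\pi_1,\pi_2)\neq0$. Then $\cN(\sigma)>0$ for all $\sigma\in\Sigma$, and for
$0<\theta<1$,
\[\sum_{\sigma\in\Sigma}\Big(\frac{q^2}{\cN(\sigma)}\Big)^\theta\ll_\theta q .\]
\end{Theorem}

This implies Theorem \ref{main}. Indeed, choose a square root $\xi$ of each
$\chi\in\cX_q$. The map $\chi\mapsto\sigma_\xi$ is at most two-to-one, and
$\cN(\chi)\geq\cN(\sigma_\xi)$ by \eqref{twist} and \eqref{HK}. This gives
\eqref{main2}. By Markov's inequality, at least half of the $\chi$ then satisfy
$\cN(\chi)\gg q^2$, which gives \eqref{main1}.

\section{The Yoshida Lift}\label{yoshida}

\subsection{The group $\GSp(4)$}

Let $W=\Q^4$ be the space of row vectors with symplectic basis
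$e_1,e_2,e_1',e_2'$, and let $W_i$ be the plane spanned by $e_i,e_i'$. Let
$G=\GSp(W)$, with similitude character $\nu$. Let $H$ be the subgroup preserving
both $W_1$ and $W_2$; it consists of the pairs in $\GL(2)^2$ with equal
determinants. We write $[G]$ and $[H]$ for the adelic quotients modulo the
scalars, with their invariant probability measures.

Let $K=K_\infty\prod_pK_p$ be the standard maximal compact subgroup of $G(\A)$,
and $K_0(N)\subset\prod_pK_p$ the Siegel congruence subgroup. In $2\times2$
blocks, put
\[n(S)=\begin{pmatrix}1&S\\&1\end{pmatrix},\qquad
m(A)=\begin{pmatrix}A&\\&{}^tA^{-1}\end{pmatrix},\qquad
d(u)=\begin{pmatrix}u&\\&1\end{pmatrix}.\]
The group acts on functions by $(gF)(x)=F(xg)$.

For a line $v\subset W$, identified with any generator, and $x\in G(\A)$, define
\[\Ht_v(x)=|\nu(x)|\,\|vx\|^{-2},\qquad\Ht(x)=\max_v\Ht_v(x),\]
where $\|\cdot\|$ is the standard adelic norm. We write $F_v$ for the constant
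term of a function $F$ along the unipotent radical of the stabilizer of $v$.

Let $v_0=e_2'$. Its stabilizer is the Klingen parabolic $P$, whose modulus
character is $\Ht_{v_0}^2$. For $b\in P$ let $\bar b\in\GL(2)$ be its action on
$v_0^\perp/v_0$ in the basis $e_1,e_1'$.

For a prime $p$ and a Lagrangian plane $\fl\subset\FF_p^4$, choose
$g_\fl\in G(\Q_p)$ such that $\Z_p^4g_\fl^{-1}$ is the preimage of $\fl$ in
$\Z_p^4$. There are $(p+1)(p^2+1)$ Lagrangians. Of these, $(p+1)^2$ are
\emph{split}, meaning sums of a line in $W_1$ and a line in $W_2$. The other
$p^3-p$ are graphs of anti-isometries $W_1\to W_2$, and form one orbit under
$H(\Z_p)$. On $K_p$-invariant functions define
\[\TT_p=\frac1{(p+1)(p^2+1)}\sum_{\fl}g_\fl,\qquad
\cT_p=\frac1p\sum_{\fl\text{ split}}g_\fl .\]
A function in the image of $\cT_p$ is invariant under $H(\Z_p)$ and under the
principal congruence subgroup of level $p$. For square-free $r$ put
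$\cT_r=\prod_{p\mid r}\cT_p$.

\subsection{The lift and its constant term}

Let $\omega$ be the Weil representation of $\Symp(4,\R)$ on Schwartz functions
on $D_\infty^2$. Put
\[\varphi_{ij}(\alpha,\beta)=(N_D(\alpha)N_D(\beta))^{k-1}P_{ij}(\alpha,\beta)\,
e^{-2\pi(N_D(\alpha)+N_D(\beta))}.\]
The factor in front of the Gaussian is a polynomial, harmonic and homogeneous of
degree $2k-2$ in each of $\alpha$ and $\beta$. The lattices $I_{ij}$ have level
$N$ and square discriminant. Hence
\[F(x)=\sum_{i,j}\sum_{\alpha,\beta\in I_{ij}}(\omega(x)\varphi_{ij})(\alpha,\beta),
\qquad x\in\Symp(4,\R),\]
extends to a $K_0(N)$-invariant automorphic form on $[G]$. Adelically, $F$ is a
finite sum of theta lifts from $\mathrm{GSO}(D)$ of vectors in
$\pi_h'\otimes\pi_h'$, where $\pi_h'$ is the representation generated by
$\phi_h$. The finite Schwartz function is the characteristic function of
$\widehat\cO^2$. This is Yoshida's construction \cite{Yo}, cf.\ \cite[\S1]{BFS}.

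For $z=(z_1,z_2)\in\cH^2$ with imaginary parts $y_1,y_2$, let
$x_z\in\SL(2,\R)^2$ be the usual upper triangular element taking $(i,i)$ to $z$.
The restriction of $F$ to $\SL(2,\R)^2$ is holomorphic of weight $(2k,2k)$, and
so is that of each translate of $F$ by $G(\A_{\rm fin})$. For $m,n\geq1$, the
Fourier coefficient of $F$ of index
$\left(\begin{smallmatrix}m&t/2\\t/2&n\end{smallmatrix}\right)$ along the group
$\{n(S)\}$ takes at $x_z$ the value
\begin{equation}\label{fourier}
a(m,t,n)\,(mn)^{k-1/2}(y_1y_2)^ke(mz_1+nz_2).
\end{equation}

\begin{Proposition}\label{propF}
\leavevmode
\begin{enumerate}
\item $F$ is an eigenfunction of the spherical Hecke algebra at every $p\nmid2N$.
\item The constant term of $F$ along the Siegel parabolic is zero.
\item There is a nonzero $K$-finite function $F^\flat:G(\A)\to\pi_h$ such that
\[F_{v_0}(bx)=\Ht_{v_0}(b)\,F^\flat(x)(\bar b)\qquad(b\in P(\A),\ x\in G(\A)).\]
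\end{enumerate}
\end{Proposition}

\begin{proof}
(1) By the Eichler commutation relations \cite{Yo}, a spherical Hecke operator of
$G(\Q_p)$ acts on the characteristic function of $\cO_p^2$ in the same way as a
spherical Hecke operator of the orthogonal similitude group. These local
identities do not involve the Archimedean data, and $\phi_h$ is an eigenfunction.

(2) As $D$ is anisotropic, only $\alpha=\beta=0$ contributes to this constant
term. That term of the theta kernel is invariant under the special orthogonal
group, so it integrates to zero against $\pi_h'\otimes\pi_h'$.

(3) Integration over the center of the unipotent radical of $P$ retains the terms
with $N_D(\beta)=0$, that is, $\beta=0$. These are invariant under the whole
radical. On them $b\in P(\A)$ acts by $\Ht_{v_0}(b)$ times the action of $\bar b$
in the Weil representation of degree one. So $F^\flat(x)$ is a theta lift of
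$\pi_h'\otimes\pi_h'$ to $\GL(2)$, and it lies in $\pi_h$ by Shimizu's theorem
\cite{Sh}. Likewise $F_{e_1'-e_2'}$ consists of the terms with $\alpha=\beta$. It
is nonzero because $a(1,2,1)\neq0$, and so $F^\flat\neq0$.
\end{proof}

Thus $F^\flat(bx)=\Ht_{v_0}(b)\pi_h(\bar b)F^\flat(x)$. In other words, $F^\flat$
lies in the representation unitarily induced from $\pi_h$, whose invariant inner
product is $\int_K\langle\cdot,\cdot\rangle\,d\kappa$. For $\kappa\in K$, the
vector $F^\flat(\kappa)$ depends only on the components of $\kappa$ at $N\infty$,
and it is spherical outside $N$.

\subsection{Local calculation: Hecke operators and constant terms}
\label{localhecke}

Let $\kappa\in K$ and $p\nmid N$, and let $v\in\FF_p^4$ be the reduction of
$v_0\kappa_p$. Write $\kappa_pg_\fl\in b_\fl K_p$ with $b_\fl\in P(\Q_p)$. Then
$\Z_p^4b_\fl^{-1}$ is the preimage of $\fl\kappa_p^{-1}$. Intersecting this
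lattice with $v_0$ and with $v_0^\perp$ shows the following.
\begin{itemize}
\item $\Ht_{v_0}(b_\fl)$ equals $p$ if $v\in\fl$, and $p^{-1}$ otherwise.
\item The image of $\fl\cap v^\perp$ in $v^\perp/v$ is a line $\bar\fl$, and
$\Z_p^2\bar b_\fl^{-1}$ is the sublattice of index $p$ given by
$\bar\fl\kappa_p^{-1}$.
\end{itemize}
The sum of $\pi_h(\bar b_\fl)$ over the $p+1$ lines acts on spherical vectors as
$\sqrt p\,\lambda(p)$.

Call $\kappa$ \emph{special at $p$} if $v\in W_1\cup W_2$, and \emph{generic at
$p$} otherwise. The special elements have measure $2/(p^2+1)$. In the generic
case the $W_1$-component of $v$ spans a distinguished line of $v^\perp/v$. Let
$V_p$ be the operator $\pi_h(\bar b_\fl)$ belonging to this line. We may take
$V_p=\pi_h(\diag(p^{-1},1))$ if the line is spanned by $e_1'\kappa_p$, and a
$\GL(2,\Z_p)$-conjugate of this operator in general. Put
\[\tau_p(s,\kappa)=\begin{cases}
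(p^s+p^{-1-s})V_p+p^{-1/2-s}\lambda(p),&\kappa\text{ generic at }p,\\
(p^{1/2+s}+p^{-1/2-s})\lambda(p),&\kappa\text{ special at }p.\end{cases}\]

\begin{Lemma}\label{tau}
Let $r$ be square-free and prime to $N$, and write $\cT_r=\frac1r\sum_gg$ as in
its definition. Then for $s\in\CC$,
\[\frac1r\sum_g\Ht_{v_0}(\kappa g)^sF^\flat(\kappa g)
=\prod_{p\mid r}\tau_p(s,\kappa)\,F^\flat(\kappa).\]
\end{Lemma}

\begin{proof}
The sum factors over the primes dividing $r$, so let $r=p$ and
$\fl=\fl_1\oplus\fl_2$. The term belonging to $\fl$ is
$\Ht_{v_0}(b_\fl)^{1+s}\pi_h(\bar b_\fl)F^\flat(\kappa)$.

Suppose $v=v_1+v_2$ with $0\neq v_i\in W_i$. One split $\fl$ contains both $v_i$,
and $2p$ contain exactly one of them. All of these give the distinguished line.
The remaining $p^2$ have $\fl_i=\langle u_i+a_iv_i\rangle$, where
$\langle u_i,v_i\rangle=1$ and $a_i\in\FF_p$. For them $\bar\fl$ is spanned by
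$u_1-u_2+(a_1+a_2)v_1$, so each other line occurs $p$ times. The total is
\[\frac1p\Big(p^{1+s}V_p+p^{-1-s}\big(2pV_p+p(\sqrt p\,\lambda(p)-V_p)\big)\Big)
=\tau_p(s,\kappa).\]
If instead $v\in W_1$, then $\bar\fl=\fl_2$, and one of the $p+1$ choices of
$\fl_1$ contains $v$. The total is
$\frac1p(p^{1+s}+p\cdot p^{-1-s})\sqrt p\,\lambda(p)$. The case $v\in W_2$ is the
same.
\end{proof}

\section{Spectral Side}\label{spectral}

\subsection{The mollifier}\label{mollifier}

By the Rankin--Selberg method there is a prime $\ell>100$ with $\ell\nmid N$ and
$|\lambda(\ell)|\geq\frac12$. Fix one. For $2\leq X\leq q^{1/4}$ let $\mathcal D$
be the set of square-free $d\leq X$ prime to $2N\ell$. The same method gives
\begin{equation}\label{mertens}
\sum_{d\in\mathcal D}\frac{\lambda(d)^2}d\gg\log X,\qquad
\prod_{p\leq X}\Big(1+\frac{\lambda(p)^2}p\Big)\ll\log X .
\end{equation}
Define a polynomial in variables $t_p$ by
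\begin{equation}\label{moll}
\big(t_\ell-(\ell^{1/2}+\ell^{-1/2})\lambda(\ell)\big)
\sum_{d\in\mathcal D}\prod_{p\mid d}
\Big(\frac{2\lambda(p)^2}p-\frac{\lambda(p)}{\sqrt p}t_p\Big)
=\sum_r\fm(r)\prod_{p\mid r}t_p .
\end{equation}
Here $r\leq\ell X$ is square-free and prime to $2N$, and $\sum_r|\fm(r)|\ll X$.
We make three substitutions in \eqref{moll}:
\begin{itemize}
\item $t_p=\lambda_{\pi_1}(p)\lambda_{\pi_2}(p)$ gives a real number
$\cM(\pi_1,\pi_2)$;
\item $t_p=\cT_p$ gives an operator $\cM$, which we apply to $F$;
\item $t_p=\tau_p(s,\kappa)$ gives an operator $\cM(s,\kappa)$ on $\pi_h$.
\end{itemize}
By Lemma \ref{tau},
\begin{equation}\label{kill}
(\cM F)^\flat(\kappa)=\cM(0,\kappa)F^\flat(\kappa),
\quad\text{which is $0$ if $\kappa$ is special at $\ell$.}
\end{equation}

By \eqref{tr2}, the main term of the mollified first moment is obtained by
putting $t_p=\lambda(p)/\sqrt p$. Hence, for every $\sigma\in\Sigma$,
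\begin{equation}\label{first}
\sum_{\pi_1,\pi_2\in\cF(\sigma)}w(\pi_1,\pi_2)\cM(\pi_1,\pi_2)
=-2a(1,2,1)\sqrt\ell\,\lambda(\ell)\dim\sigma
\sum_{d\in\mathcal D}\frac{\lambda(d)^2}d+O(X^3).
\end{equation}

\subsection{The second moment as a restriction norm}

Put
\begin{gather*}
S(\sigma)=\sum_{\pi_1,\pi_2\in\cF(\sigma)}
w(\pi_1,\pi_2)^2\cM(\pi_1,\pi_2)^2R(\pi_1)R(\pi_2),\\
I(\cM)=\int_{[H]}\big(\TT_q|\cM F|^2\big)(x)\,dx .
\end{gather*}

\begin{Theorem}[Main Theorem, spectral side]\label{mainspectral}
We have $\sum_{\sigma\in\Sigma}S(\sigma)\ll q\,I(\cM)$.
\end{Theorem}

\begin{proof}
We may assume $I(\cM)<\infty$. On $\Symp(4,\R)$ we have
$\cT_rF(x)=\frac1r\sum_\gamma F(\gamma x)$, where $\gamma=(\gamma_1,\gamma_2)\in
H(\Q)$ and each $\gamma_i$ runs over the matrices
$\left(\begin{smallmatrix}a_i&b_i\\&r/a_i\end{smallmatrix}\right)$ with
$a_i\mid r$ and $b_i$ modulo $r/a_i$. Summing over the $b_i$ shows that the
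Fourier coefficients of $\cM F$ are given by \eqref{fourier} with $a$ replaced by
\[a_\cM(m,t,n)=\sum_r\fm(r)\sum_{\substack{a_1\mid(r,m)\\a_2\mid(r,n)}}
a\Big(\frac{mr}{a_1^2},\frac{tr}{a_1a_2},\frac{nr}{a_2^2}\Big).\]
The rational numbers $t$ that occur have denominators prime to $q$, so they can
be reduced modulo $q$. We now use the Hecke relations, \eqref{tr1}, and the
identity $\Theta_\sigma(ut,u^2\Delta)=\Theta_\sigma(t,\Delta)$ with
$u=r/(a_1a_2)$. For $(mn,Nq)=1$ and $\eta(mn)=-1$ they give
\[\sum_{\pi_1,\pi_2\in\cF(\sigma)}w(\pi_1,\pi_2)\cM(\pi_1,\pi_2)
\lambda_{\pi_1}(m)\lambda_{\pi_2}(n)=\sum_ta_\cM(m,t,n)\Theta_\sigma(t,mn).\]
Call the left side $A_\sigma(m,n)$. By Lemma \ref{bessel}, for these $m,n$,
\begin{equation}\label{AB}
\sum_{\sigma\in\Sigma}|A_\sigma(m,n)|^2\leq3\sum_{j\in\FF_q^\times}|B_j(m,n)|^2,
\qquad B_j(m,n)=\sum_ta_\cM(m,t,n)e(-jt/q).
\end{equation}

Let $n_j=n\left(\begin{smallmatrix}0&j/q\\j/q&0\end{smallmatrix}\right)\in G(\Q_q)$.
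The function $\cM F$ is invariant under $d(\widehat\Z^\times)$, and conjugation
by this group permutes the $n_j$ transitively modulo $K_q$. Hence
\[\frac1{q-1}\sum_{j\in\FF_q^\times}\int_{[\SL(2)^2]}|\cM F(xn_j)|^2dx
=\int_{[H]}|\cM F(xn_1)|^2dx,\]
with probability measures on both sides. The lattice
$\Z_q^4\,n_1^{-1}\diag(1,1,q,q)$ is the preimage of the non-split Lagrangian
$\fl=\{(a_1,a_2,-a_2,-a_1)\}$. So $n_1\in H(\Q_q)g_\fl K_q$. The same holds for
every non-split $\fl$, since these form one orbit. They make up more than half of
all Lagrangians, and therefore
\begin{equation}\label{humbert}
\sum_{j\in\FF_q^\times}\int_{[\SL(2)^2]}|\cM F(xn_j)|^2dx\leq2q\,I(\cM).
\end{equation}

The function $(y_1y_2)^{-k}\cM F(x_zn_j)$ is a holomorphic modular form of weight
$(2k,2k)$ for a product of congruence subgroups. By \eqref{humbert} it is
square-integrable, hence cuspidal. Its Fourier coefficients are
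$B_j(m,n)(mn)^{k-1/2}$. Put $U(y)=y^{2k-1}e^{-4\pi y}$. Parseval's identity and
the equidistribution of long closed horocycles give
\[\lim_{y\to0}y^2\sum_{m,n\geq1}|B_j(m,n)|^2U(my)U(ny)
=\int_{[\SL(2)^2]}|\cM F(xn_j)|^2dx .\]
On the other side we detect $\eta(mn)=-1$ by $\frac12(1-\eta(m)\eta(n))$. Then
\eqref{RS} gives
\[\lim_{y\to0}y^2\sum_{\substack{(mn,Nq)=1\\\eta(mn)=-1}}|A_\sigma(m,n)|^2U(my)U(ny)
=\frac12\Big(\int_0^\infty U(y)\,dy\Big)^2S(\sigma).\]
Both limits are taken with $q$ fixed. The theorem now follows from \eqref{AB} and
\eqref{humbert}.
\end{proof}

\section{Geometric Side}\label{geometric}

\begin{Theorem}[Main Theorem, geometric side]\label{maingeometric}
There are constants $A,\delta>0$ such that, for $2\leq X\leq q^{1/4}$,
\[I(\cM)\ll\log q\,\log X+X^Aq^{-\delta}.\]
\end{Theorem}

Fix a smooth function $\psi:\R_{>0}\to[0,1]$ that vanishes on $(0,1]$ and equals
$1$ on $[2,\infty)$. For linear combinations $F_1,F_2$ of translates of $F$, put
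\[\Psi[F_1,F_2]=F_1\overline{F_2}-\sum_v\psi(\Ht_v)F_{1,v}\overline{F_{2,v}},
\qquad B(F_1,F_2)=\int_{[G]}\Psi[F_1,F_2](x)\,dx .\]
The sum runs over all lines in $W$ and is locally finite. Then
\[|\cM F|^2=\Psi[\cM F,\cM F]+\cC,\qquad\cC=\sum_v\psi(\Ht_v)|(\cM F)_v|^2 .\]
Theorem \ref{maingeometric} follows from Propositions \ref{equi}, \ref{bulk} and
\ref{cusp} below.

\subsection{Equidistribution of the bounded part}

\begin{Lemma}\label{bounded}
For square-free $r,r'\leq\ell X$ prime to $N$, the function
$\Psi[\cT_rF,\cT_{r'}F]$ and its Lie derivatives up to any fixed order are
$O(X^{O(1)})$ on $[G]$.
\end{Lemma}

\begin{proof}
Proposition \ref{propF}(3) gives $F_v\ll\Ht_v$. Suppose $v\neq v'$ and
$\Ht_v(x)\Ht_{v'}(x)>1$. The product formula forces $\langle v,v'\rangle=0$. The
image of $v'$ in $v^\perp/v$ has height at least $\Ht_{v'}(x)$, and cusp forms
decay rapidly. So for every $A>0$,
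\begin{equation}\label{decay1}
F_v(x)\ll_A\Ht_v(x)\Ht_{v'}(x)^{-A}.
\end{equation}

On a Siegel set with torus part $m(\diag(y_1^{1/2},y_2^{1/2}))$, where
$y_2\gg y_1\gg1$, we have $\Ht\asymp\Ht_{v_0}=y_2$. An automorphic form differs
from its constant term along a maximal parabolic by a function that decays
rapidly in the corresponding simple root \cite[I.2.10]{MW}. With Proposition
\ref{propF}(2) and (3), this gives
\[F-F_{v_0}\ll y_2^{O(1)}(y_1/y_2)^A,\qquad F\ll y_2^{O(1)}y_1^{-A},\qquad
F_{v_0}\ll y_2y_1^{-A},\]
where the exponents $O(1)$ are independent of $A$. As
$\max(y_1,y_2/y_1)\geq y_2^{1/2}$, we get $F-F_{v_0}\ll y_2^{-A}$ for every $A$.
Combining this with \eqref{decay1} when $v\neq v_0$, we obtain for all $x$ and $v$
\begin{equation}\label{decay2}
F(x)\ll\Ht(x),\qquad F(x)-F_v(x)\ll_A\Ht(x)\Ht_v(x)^{-A}.
\end{equation}

It suffices to bound $\Psi[g_1F,g_2F](x)$, where $g_1$ occurs in $\cT_r$ and
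$g_2$ in $\cT_{r'}$. Translation by $g_i$ changes each height by a factor of at
most $\ell X$. Let $Y=\Ht(x)=\Ht_u(x)$. By packing, there are $O(Y^2)$ lines with
$\Ht_v(x)\geq1$. If $Y\leq4(\ell X)^2$, the bounds $F,F_v\ll\Ht$ suffice.
Otherwise $\psi(\Ht_u(x))=1$ and $\Ht_u(xg_i)\geq Y^{1/2}$. Then \eqref{decay2}
shows that the term $v=u$ cancels $F(xg_1)\overline{F(xg_2)}$ up to $O(1)$. By
\eqref{decay1} with $v'=u$, the other terms contribute $O(1)$.

Lie derivatives of $F$ satisfy the same estimates. Those of $\psi(\Ht_v)$ are
bounded and supported where $1\leq\Ht_v\leq2$. So the argument applies to the
derivatives of $\Psi$ as well.
\end{proof}

\begin{Proposition}\label{equi}
For some $A,\delta>0$,
\[\int_{[H]}\TT_q\Psi[\cM F,\cM F](x)\,dx=B(\cM F,\cM F)+O(X^Aq^{-\delta}).\]
\end{Proposition}

\begin{proof}
We use the spectral gap of \cite{Oh,COU}: there is an absolute $\delta_0>0$ such
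that $\TT_q$ has norm $O(q^{-\delta_0})$ on the $K_q$-invariant functions in
$L^2([G])$ that are orthogonal to all characters.

Let $\Psi=\Psi[\cT_rF,\cT_{r'}F]$. It is invariant under $d(\widehat\Z^\times)$,
so it is orthogonal to the nontrivial characters. By Lemma \ref{bounded}, the
function $\Psi_0=\TT_q\Psi-\int_{[G]}\Psi$ and its Lie derivatives of bounded
order have $L^2$-norm $O(X^{O(1)}q^{-\delta_0})$. Also $\Psi_0$ is invariant under
the principal congruence subgroup of level $Nrr'$, which has index $O(X^{O(1)})$.
The Sobolev inequality gives, for some fixed $C$,
\[\Psi_0(x)\ll X^C\min\big(1,\ q^{-\delta_0}\Ht(x)^C\big).\]
The part of $[H]$ where $\Ht>Y$ has measure $O(1/Y)$. We take
$Y=q^{\delta_0/(C+1)}$ and sum over $r$ and $r'$.
\end{proof}

\subsection{Local calculation: the gain from the mollifier}

Let $p\nmid N$, and let $u$ be the spherical vector in the Kirillov model of
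$\pi_{h,p}$. Thus $u(p^j)=\lambda(p^j)p^{-j/2}$ for $j\geq0$, and $u(p^j)=0$ for
$j<0$. For $s'\geq0$ put
\[\langle u_1,u_2\rangle_{s'}=\int_{\Q_p^\times}u_1(y)\overline{u_2(y)}|y|^{s'}d^\times y .\]
For $s'=0$ this is the invariant inner product. Define
\[E_p(s)=\frac{2\lambda(p)^2}p-\frac{\lambda(p)}{\sqrt p}\tau_p(s,\kappa),\qquad
Z_p(s,s',\kappa)=\sum_{i,j\in\{0,1\}}
\frac{|\langle E_p(s)^iu,E_p(0)^ju\rangle_{s'}|}{\langle u,u\rangle_{s'}} .\]

\begin{Lemma}\label{local}
Let $p\leq X$, $|s|\leq1/\log X$ and $0\leq s'\leq1/\log X$. If $\kappa$ is
special at $p$, then $Z_p\ll1$. If $\kappa$ is generic at $p$, and either $s'=0$
or $V_p=\pi_h(\diag(p^{-1},1))$, then
\[Z_p(s,s',\kappa)=1+\frac{\lambda(p)^2}p+O(\epsilon_p),\qquad
\epsilon_p=\frac{\log p}{p\log X}+\frac1{p^2}.\]
\end{Lemma}

\begin{proof}
In the special case $E_p(s)$ is a bounded scalar. In the generic case we may
assume $V_pu(y)=u(y/p)$, after conjugating if $s'=0$. Normalize the pairing so
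that $\langle u,u\rangle=1$. Then
\begin{gather*}
\langle V_pu,V_pu\rangle=p^{-s'},\qquad
\langle V_pu,u\rangle=\langle u,V_pu\rangle=\lambda(p)p^{-1/2-s'}+O(p^{-3/2}),\\
E_p(s)=\frac{\lambda(p)^2}p(2-p^{-s})-\frac{\lambda(p)}{\sqrt p}(p^s+p^{-1-s})V_p .
\end{gather*}
It follows that
\[\langle E_p(s)u,u\rangle=\frac{\lambda(p)^2}p(2-p^{-s}-p^{s-s'})+O(p^{-2})
\ll\epsilon_p ,\]
and likewise $\langle u,E_p(0)u\rangle\ll\epsilon_p$. Finally,
\[\langle E_p(s)u,E_p(0)u\rangle=\lambda(p)^2p^{-1+s-s'}+O(p^{-2})
=\frac{\lambda(p)^2}p+O(\epsilon_p).\qedhere\]
\end{proof}

Note that $\sum_{p\leq X}\epsilon_p\ll1$.

\subsection{The regularized norm}

\begin{Proposition}\label{bulk}
We have $B(\cM F,\cM F)\ll(\log X)^2$.
\end{Proposition}

\begin{proof}
For $g\in G(\A_{\rm fin})$,
\[\Psi[gF_1,gF_2](x)-\Psi[F_1,F_2](xg)
=\sum_v\big(\psi(\Ht_v(xg))-\psi(\Ht_v(x))\big)F_{1,v}(xg)\overline{F_{2,v}(xg)}.\]
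We integrate over $[G]$, unfold the sum, and write $x=b\kappa$ with
$y=\Ht_{v_0}(b)$. The factor $y^2$ from the two constant terms cancels the
modulus character. Since $\int_0^\infty(\psi(ty)-\psi(y))\,dy/y=\log t$, we get
\begin{equation}\label{cocycle}
B(gF_1,gF_2)-B(F_1,F_2)=C_1\int_K\log\Ht_{v_0}(\kappa g)\,
\langle F_1^\flat(\kappa g),F_2^\flat(\kappa g)\rangle\,d\kappa,
\end{equation}
where $C_1$ depends only on the normalization of measures. The unfolded integral
converges absolutely, because $y$ stays in a compact set. In particular, $B$ is
invariant under $\prod_pK_p$.

Let $g$ be trivial at $2N\infty$. By Proposition \ref{propF}(1), the average of
$gF$ over $\prod_{p\nmid2N}K_p$ is a multiple of $F$. The average of $gF^\flat$ is
the same multiple of $F^\flat$. Hence
\[B(F,gF)=C_2\langle F^\flat,gF^\flat\rangle,\qquad
C_2=B(F,F)/\langle F^\flat,F^\flat\rangle .\]
Now let $g_1,g_2$ be trivial at $2N\infty$, and apply \eqref{cocycle} with
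$g=g_1$, $F_1=F$ and $F_2=g_1^{-1}g_2F$. Since the induced representation is
unitary, this yields
\[B(g_1F,g_2F)=\int_K\big(C_2+C_1\log\Ht_{v_0}(\kappa g_1)\big)
\langle F^\flat(\kappa g_1),F^\flat(\kappa g_2)\rangle\,d\kappa .\]
By Lemma \ref{tau} it follows that $B(\cM F,\cM F)=C_2J(0)+C_1J'(0)$, where
\[J(s)=\int_K\langle\cM(s,\kappa)F^\flat(\kappa),\cM(0,\kappa)F^\flat(\kappa)\rangle\,d\kappa\]
is an entire function.

Let $|s|\leq1/\log X$. Expand both mollifiers as sums over $\mathcal D$. Each
resulting inner product is a product of local ones, and the places dividing
$N\ell\infty$ contribute $O(1)$. We take absolute values and extend the sums to
all square-free integers composed of primes $p\leq X$, $p\nmid2N\ell$. This gives
\[J(s)\ll\prod_{p\leq X,\ p\nmid2N\ell}\int_{K_p}Z_p(s,0,\kappa)\,d\kappa_p
\ll\log X,\]
by Lemma \ref{local} and \eqref{mertens}, since the special elements have measure
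$O(p^{-2})$. Cauchy's estimate then gives $J'(0)\ll(\log X)^2$.
\end{proof}

\subsection{Orbital decomposition of the cusp term}

\begin{Proposition}\label{cusp}
We have $\int_{[H]}\TT_q\cC(x)\,dx\ll\log q\,\log X$.
\end{Proposition}

\begin{proof}
By strong approximation, the integral is the mean of $\TT_q\cC$ over
$\Gamma_0(N)^2\backslash\SL(2,\R)^2$. Let $x\in\SL(2,\R)^2$, and let
$v=v_0\gamma$ with $\gamma\in\Symp(4,\Z)$. In $G(\A)$ write $\gamma x=b\kappa$,
with $b\in P(\R)\cap\Symp(4,\R)$ and $\kappa\in K$. Then $\kappa_p=\gamma$ for
all $p$.

We apply Section \ref{localhecke} at the prime $q$. Each line $\bar\fl$ arises
from one Lagrangian that contains $v$ and from $q^2$ that do not. Put
$t=\Ht_v(x)$, and let $\TT_q'$ be the average over the $q+1$ Hecke neighbours on
$\GL(2)$. The contribution of $v$ to $\TT_q\cC(x)$ is then
\begin{equation}\label{oneline}
t^2\,\frac{q^2\psi(qt)+\psi(t/q)}{q^2+1}\,
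\big(\TT_q'|(\cM F)^\flat(\kappa)|^2\big)(\bar b).
\end{equation}
The middle factor is at most $1$, and it vanishes unless $t\geq1/q$.

\emph{The degenerate orbits.} If $v$ lies in $W_1$ or $W_2$, then $\kappa$ is
special at $\ell$. So \eqref{oneline} vanishes by \eqref{kill}.

\emph{The other orbits.} Every other line has the form
$(c_1e_1'+c_2e_2')\gamma'$, with coprime $c_1,c_2\geq1$ and
$\gamma'\in\SL(2,\Z)^2$. The stabilizer of $c_1e_1'+c_2e_2'$ in $\SL(2,\Z)^2$ is
the group of upper unipotent pairs. We take $\gamma=\gamma_c\gamma'$, where
$\gamma_c=m(A)$ and $A\in\SL(2,\Z)$ has first row $(c_2,-c_1)$. If
$\gamma'x(i,i)=(z_1,z_2)$, then
\[t^{-1}=\frac{c_1^2}{y_1}+\frac{c_2^2}{y_2},\qquad\bar b\,i=c_2^2z_1+c_1^2z_2 .\]
The element $\gamma_c$ is special exactly at the primes dividing $c_1c_2$. At the
other primes $V_p=\pi_h(\diag(p^{-1},1))$, because $\gamma_c$ preserves the plane
$\langle e_1',e_2'\rangle$. Since $\gamma'$ permutes the split Lagrangians, we
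have $(\cM F)^\flat(\kappa)=\cM(0,\gamma_c)F^\flat(\kappa)$.

Let $(h_j)$ be an orthonormal basis of the finite-dimensional space spanned by
$F^\flat(K)$. This space is stable under the maximal compact subgroup of
$\GL(2,\A)$. Put $\Phi_c=\sum_j|\cM(0,\gamma_c)h_j|^2$, so that
$|(\cM F)^\flat(\kappa)|^2\ll\Phi_c$. The function $\Phi_c$ is invariant under
$\SO(2)$ and under the upper triangular matrices in $\GL(2,\widehat\Z)$. We view
it as a function on $\Z\backslash\cH$ and write $\Phi_c^0(y)$ for its mean at
height $y$. The corresponding mean of $\TT_q'\Phi_c$ is
\[\Phi_c^1(y)=\frac{q\,\Phi_c^0(y/q)+\Phi_c^0(qy)}{q+1}.\]

Now we unfold the sum over $\gamma'$, integrate over the real parts of $z_1,z_2$,
and put $a_i=c_i^2/y_i$. The orbit $c=(c_1,c_2)$ contributes
\[\ll\frac1{(c_1c_2)^2}\iint_{a_1+a_2\leq q}
\Phi_c^1\Big((c_1c_2)^2\frac{a_1+a_2}{a_1a_2}\Big)\frac{da_1\,da_2}{(a_1+a_2)^2}.\]
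Write $(a_1,a_2)=(\vartheta a,(1-\vartheta)a)$ with $0<\vartheta<1$ and
$0<a\leq q$. The measure becomes $d\vartheta\,da/a$. The argument of $\Phi_c^1$
is proportional to $1/a$ and exceeds $1/q$. With $s'=1/\log q$, the double
integral is therefore at most
\[\int_{1/q}^\infty\Phi_c^1(y)\frac{dy}y\leq\int_{1/q^2}^\infty\Phi_c^0(y)\frac{dy}y
\ll\int_0^\infty\Phi_c^0(y)y^{s'}\frac{dy}y .\]

By Parseval's identity, the last integral equals
\[\sum_j\int_{\A^\times}|\mathcal W_j(\diag(y,1))|^2|y|^{s'}d^\times y,\]
where $\mathcal W_j$ is the Whittaker function of $\cM(0,\gamma_c)h_j$. Expand the
mollifier as in the proof of Proposition \ref{bulk}. Each term is an Euler
product, whose factor at $p\nmid N$ is a pairing $\langle\cdot,\cdot\rangle_{s'}$.
The places dividing $N\ell\infty$ contribute $O(1)$. Lemma \ref{local} and
\eqref{mertens} bound the total by
\[\ll\sum_{(n,N)=1}\frac{\lambda(n)^2}{n^{1+s'}}
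\prod_{p\leq X,\ p\nmid2N\ell}Z_p(0,s',\gamma_c)
\ll(c_1c_2)^{1/2}\log q\,\log X .\]
Here $(c_1c_2)^{1/2}$ absorbs a bounded factor for each prime dividing $c_1c_2$.
Since $\sum_c(c_1c_2)^{-3/2}$ converges, the proof is complete.
\end{proof}

\section{Applications}\label{applications}

\subsection{A positive proportion of nonvanishing}

\begin{proof}[Proof of Theorem \ref{adelic}]
Take $X=q^{\alpha}$ with $\alpha=\min(\frac14,\delta/A)$, where $A$ and $\delta$
are as in Theorem \ref{maingeometric}. Theorems \ref{mainspectral} and
\ref{maingeometric} give
\begin{equation}\label{secondmoll}
\sum_{\sigma\in\Sigma}S(\sigma)\ll q(\log q)^2 .
\end{equation}
By \eqref{mertens}, the first moment \eqref{first} has absolute value
$\gg q\log q$ for each $\sigma$. In particular $\cN(\sigma)>0$. The inequalities
of Cauchy--Schwarz and H\"older, together with Lemma \ref{weights}, give
\[(q\log q)^2\ll S(\sigma)\sum_{w(\pi_1,\pi_2)\neq0}\frac1{R(\pi_1)R(\pi_2)}
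\ll_\theta S(\sigma)\,\cN(\sigma)^\theta q^{2(1-\theta)} .\]
Thus $(q^2/\cN(\sigma))^\theta\ll_\theta S(\sigma)(\log q)^{-2}$. Summing over
$\sigma$ and using \eqref{secondmoll} proves the theorem.
\end{proof}

\subsection{A single character}

The use of Galois conjugation to pass from an average to an individual character
follows Rohrlich \cite{Ro}.

\begin{proof}[Proof of Corollary \ref{single}]
We can choose $\rho|_{D^\times}$, $\iota$ and $\phi_h$ to be defined over a number
field $E$ that is independent of $q$. Applying
$\varsigma\in\operatorname{Aut}(\CC/E)$ to coordinates gives a semilinear
bijection $\cA_\sigma\to\cA_{\sigma^\varsigma}$. It commutes with $M$ and with the
operators $\sqrt n\,T_n$. Now $\cN(\sigma)$ is the number of nonzero entries of
$M$ in a Hecke eigenbasis, and such a basis is unique up to scaling and order. So
$\cN(\sigma^\varsigma)=\cN(\sigma)$.

If $\xi^2=\chi$, then $\sigma_\xi$ has at least $\varphi(\ord\chi)/(2[E:\Q])$
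conjugates, and all of them lie in $\Sigma$. Theorem \ref{adelic} gives
\[\varphi(\ord\chi)\big(q^2/\cN(\sigma_\xi)\big)^\theta\ll_\theta q .\]
Take $\theta=1/(1+\epsilon)$. The last assertion follows from
$\varphi(n)\gg n/\log\log n$.
\end{proof}

\subsection{The second moment of the central values}

\begin{proof}[Proof of Theorem \ref{second}]
Take $X=2$. Then $\mathcal D=\{1\}$, and $|\cM(\pi_1,\pi_2)|\geq1$ by the choice of
$\ell$. Theorems \ref{mainspectral} and \ref{maingeometric} give
\[\sum_{\sigma\in\Sigma}\ \sum_{\pi_1,\pi_2\in\cF(\sigma)}
w(\pi_1,\pi_2)^2R(\pi_1)R(\pi_2)\ll q\log q .\]
By \eqref{twist} it remains to show that, if $\sigma=\sigma_\xi$ and
$\varepsilon_p=-1$ for all $p\mid N$, then
\begin{equation}\label{ichino}
w(\pi_1,\pi_2)\asymp
\frac{|L(\frac12,\pi_1\otimes\pi_2\otimes\pi_h)|}{q\,R(\pi_1)R(\pi_2)} .
\end{equation}

Extend each $\phi$ to $D^\times(\A)$ by
$\phi(x)=\rho(x_\infty)^{-1}\phi(x_{\rm fin})$. Up to a constant,
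$\langle M\phi_{\pi_2},\phi_{\pi_1}\rangle$ is the integral over the diagonal of
\[\Omega(x,x',x'')=
\langle(\iota(\phi_h(x''))\otimes1)\phi_{\pi_2}(x'),\phi_{\pi_1}(x)\rangle .\]
This is a pure tensor, invariant under the diagonal action of
$D_\infty^\times\widehat\cO^\times$. By Schur orthogonality,
$\|\Omega\|^2\asymp1/q$.

Ichino's formula \cite{Ich} expresses $w/\|\Omega\|^2$ as a constant times the
central value, divided by the three adjoint values at $1$, times the local
integrals of the normalized matrix coefficient of $\Omega$ at the places dividing
$Nq\infty$. The Euler factors at $Nq$, which are omitted in this form of the
formula, are $\asymp1$. At $\infty$ and at $p\mid N$ the vector is invariant, so
the local integral is a fixed volume.

At $q$, give $\PGL(2,\Z_q)$ volume $1$ and put $a_j=\diag(q^j,1)$. By the Cartan
decomposition the local integral is
\[I_q=1+\sum_{j\geq1}q^{j-1}\,\Xi_h(a_j)\tr(A_{1,j}^*A_{2,j}).\]
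Here $\Xi_h$ is the spherical function of $\pi_{h,q}$, which satisfies
$|\Xi_h(a_j)|\leq(j+1)q^{-j/2}$, and $A_{i,j}$ is the compression of
$\pi_{i,q}(a_j)$ to $\sigma$.

Realize $\pi_{i,q}=\pi(\mu,\mu^{-1})$ on $L^2(\Q_q)$, where $a_j$ acts by
$u(z)\mapsto\mu(q^j)q^{-j/2}u(q^jz)$. An orthonormal basis of $\sigma$ consists of
\[u_x=\sqrt q\,\mathbf 1_{x+q\Z_q}\quad(x\in\FF_q),\qquad
u_\infty(z)=\sqrt q\,\mu(z)^{-2}|z|^{-1}\mathbf 1_{|z|>1}.\]
The entry $\langle a_ju_0,u_\infty\rangle$ vanishes because $\mu^2$ is ramified.
The nonzero entries are $\langle a_ju_0,u_x\rangle$ with $x\neq\infty$, and
$\langle a_ju_x,u_\infty\rangle$ with $x\neq0$. There are $2q$ of them, each of
absolute value $q^{-j/2}$. Hence $|\tr(A_{1,j}^*A_{2,j})|\leq2q^{1-j}$ and
$I_q=1+O(q^{-1/2})$. This proves \eqref{ichino}.
\end{proof}

\end{document}
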